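\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title[A Yoccoz inequality on parameter rays]{A Yoccoz inequality on parameter rays\\ and Douady's landing theorem for exponential maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every repelling periodic point of an exponential map with non-escaping singular value is the landing point of a periodic dynamic ray. The singular orbit may be unbounded. This completes the Douady--Hubbard landing theorem for the exponential family and shows that its parameter space has no ghost limbs.

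The proof takes place among the maps whose singular value escapes. For parameters on the rays that bound wakes we establish a substitute for the Pommerenke--Levin--Yoccoz inequality. The missing basin of infinity is replaced by chains of inverse branches, which are controlled through a polynomial bound for the singular orbit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For an exponential map $E_\kappa(z)=e^z+\kappa$, the points whose orbits tend to $\infty$ form curves, called \emph{dynamic rays}, together with some of their endpoints \cite{SZ1}. A ray $g_s$ is labeled by its \emph{external address} $s=s_0s_1\dots$, a sequence of integers. It is parametrized by a \emph{potential} $t$ so that
$$E_\kappa(g_s(t))=g_{\sigma s}(F(t)),\qquad F(t)=e^t-1,$$
where $\sigma$ is the shift. The parameters whose singular value $\kappa$ lies on $g_s$ form the \emph{parameter ray} with address $s$ \cite{FS}. Bogdanov \cite{B} extended this classification to compositions of a polynomial with the exponential, with the aim of describing a transcendental counterpart of the exterior of the Mandelbrot set.

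Rays are important because of what they say about maps whose singular values do \emph{not} escape. For polynomials with connected Julia set this rests on the Douady--Hubbard landing theorem: periodic rays land, and every repelling or parabolic periodic point is the landing point of a periodic ray. The second half is due to Douady. Its quantitative form is the Pommerenke--Levin--Yoccoz inequality, which shows that no ``ghost limb'' is attached to a hyperbolic component of the Mandelbrot set at an irrational internal angle; see \cite{H}. Both results use the basin of infinity, and an exponential map has no such basin.

Rempe \cite{R} proved the first half of the landing theorem for all exponential maps with non-escaping singular value. He obtained the second half with the possible exception of one cycle, and the question whether this cycle can be repelling remained open; see also \cite{RS1}. It cannot if the map is attracting, parabolic or postsingularly finite (Schleicher and Zimmer \cite{SZ2}), or more generally if the singular orbit is bounded (Benini and Lyubich \cite{BL}; see Benini and Rempe \cite{BR} for other entire functions). However, $\kappa$ is an omitted value, so its orbit is unbounded as soon as it is recurrent. The recent Yoccoz-type theory of Drach and Dudko \cite{DD} also assumes bounded postsingular sets, and it excludes asymptotic values. We remove the exception.

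\begin{defn}[Escape in a strip]
We say that $\kappa$ \emph{escapes in a strip} if $E_\kappa^j(\kappa)\to\infty$ and the sequence $\Im E_\kappa^j(\kappa)$ is bounded.
\end{defn}

\begin{thm}[Landing Theorem]\label{thm:main}
Suppose that $\kappa$ does not escape, or more generally that it does not escape in a strip. Then every repelling periodic point of $E_\kappa$ is the landing point of a periodic dynamic ray.
\end{thm}

\begin{remark}
Some hypothesis is needed. For $e^z$, a periodic ray landing at the fixed point in $\{0<\Im z<\pi\}$ would stay in this strip together with its images. It would then have address $00\dots$, but that ray is real.
\end{remark}

Let $W$ be a hyperbolic component and let $\kappa_1\in\partial W$ be irrationally indifferent. The \emph{irrational subwake} at $\kappa_1$ is the part of the parameter plane squeezed between the wakes of the components that bifurcate from $W$ on the two sides of $\kappa_1$; see \cite{R,RS2}. It is known that at a non-escaping parameter $\kappa\ne\kappa_1$ of this subwake, the continuation of the attracting cycle of $W$ would be a repelling cycle at which no periodic ray lands \cite{R,BL}. So we obtain the absence of ghost limbs, conjectured in \cite{R,RS1}.

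\begin{cor}[No ghost limbs]
The only non-escaping parameter in an irrational subwake of the exponential family is its root $\kappa_1$.
\end{cor}

The main tool is the following inequality. The \emph{least period} of a word $a_0\dots a_{N-1}$ is the least $d\geq1$ such that $a_{j+d}=a_j$ whenever $j+d<N$.

\begin{thm}[Yoccoz inequality on parameter rays]\label{thm:ineq}
For all $K,n$ there is $C>0$ with the following property. Let $|\kappa|<K$, and let $\alpha$ be a repelling point of $E_\kappa$ of exact period $n$ and multiplier $\lambda$, whose cycle lies in $\D_K(0)$. Let $s$ be a periodic address such that
\begin{enumerate}
\item $\kappa=g_s(t_0)$ for some $t_0>0$;
\item there is a path $\kappa(\tau)$, $\tau\in[0,1)$, tending to $\kappa$, along which $g_s$ lands at the continuation of $\alpha$.
\end{enumerate}
Let $N$ be the number of $j\geq0$ with $F^j(t_0)<1$, and let $d$ be the least period of $s_0\dots s_{N-1}$. Then
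$$\log|\lambda|\leq C\,\frac{(1+\log d)^2}{d}.$$
\end{thm}

Thus a definitely repelling cycle forces the singular orbit to follow a short periodic pattern until it leaves for $\infty$. The proofs go in four steps.
\begin{enumerate}
\item Bound the singular orbit, up to the time when it leaves, by a polynomial in $d$.
\item Beyond this bound, find a wide vertical strip on which all inverse branches exist after one slit is removed. The pullbacks of the strip serve as collars for the rays.
\item Project the collars to the quotient torus at $\alpha$, show that they overlap boundedly, and compare length with area.
\item Approach a counterexample to Theorem~\ref{thm:main} by parameter rays. The inequality then forces its singular value to be periodic, which is impossible.
\end{enumerate}
The comparison of length and area on the quotient torus comes from the classical inequality \cite{H}. The use of the parameter plane to prove landing theorems for exponential maps is due to Rempe \cite{R}. As in \cite{B}, we divide the singular orbit into a finite part in a large disk and a part with precise asymptotics. Here we need, and prove, an explicit bound for the radius of that disk. We treat only the exponential family.

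\subsubsection*{Structure of the article}
Section~\ref{sec:rays} lists the known results that we use and adds three lemmas. Step (1) is carried out in Section~\ref{sec:orbit}, steps (2) and (3) in Section~\ref{sec:chains}, and step (4) in Section~\ref{sec:landing}. Appendix A contains two estimates for inverse branches.

\section{Escaping set of exponential maps}\label{sec:rays}

We write $E=E_\kappa$, $v_j=E^j(\kappa)$ and $P=\{v_j:j\geq0\}$. The map $E^m$ has no critical points, and its singular values are $v_0,\dots,v_{m-1}$. For $a\in\Z$ put
$$L_a(z)=\Log(z-\kappa)+2\pi ia.$$

\begin{thm}[Rays with bounded addresses \cite{SZ1,FS}]\label{thm:rays}
Given $K$ and $A$, there is $t_*$ such that for $|\kappa|<K$ and every address $r$ with all $|r_j|\leq A$, the ray $g_r$ is defined on $[t_*,\infty)$, depends continuously on $\kappa$, and satisfies there
\begin{equation}\label{eqn:asymp}
|g_r(t)-t-2\pi ir_0|<1/4,\qquad |g_r'(t)-1|<1/4.
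\end{equation}
Rays are extended to smaller potentials by lifting. The ray $g_r$ extends to $(0,\infty)$ unless $\kappa$ lies on some $g_{\sigma^jr}$ with $j\geq1$. Rays are injective and pairwise disjoint.
\end{thm}

A ray \emph{lands} if it is defined on $(0,\infty)$ and has a finite limit as $t\to0$. If a periodic ray lands, then no ray of its cycle contains the omitted value $\kappa$.

\begin{thm}[Known landing results \cite{R,SZ2}]\label{thm:known}\
\begin{enumerate}
\item If $\kappa$ does not escape, every periodic ray lands at a repelling or parabolic periodic point.
\item If $E$ has an attracting or parabolic cycle, every repelling periodic point is the landing point of a periodic ray.
\item If a periodic ray lands at a repelling point, then for nearby parameters it lands at the continuation of this point, uniformly in the parameter.
\item Periodic rays with a common landing point have the same period.
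\end{enumerate}
\end{thm}

Let $\mathcal H$ be the set of parameters with an attracting cycle.

\begin{thm}[Known facts on the parameter plane \cite{EL,RS1}]\label{thm:param}\
\begin{enumerate}
\item An exponential map has at most one non-repelling cycle.
\item As functions of $\kappa$, periodic points have only algebraic singularities and stay finite. Their multipliers are non-constant.
\item Escaping parameters and parameters with an indifferent cycle lie in $\overline{\mathcal H}$.
\end{enumerate}
\end{thm}

In particular, there are only countably many parabolic parameters.

\begin{lmm}[Addresses are bounded]\label{lmm:address}
For all $K,n$ there is $A$ with the following property. If $|\kappa|<K$ and a periodic ray $g_s$ lands on a cycle of period $n$ in $\D_K(0)$, then $|s_j|\leq A$ for all $j$.
\end{lmm}
\begin{proof}
If two rays land together, their first entries differ by at most $1$. Otherwise the curve that they form would be linked at $\infty$ with its $2\pi i$-translate, from which it is disjoint. So if some $|s_j|>A$, then any $n$ consecutive entries of $s$ include one of modulus at least $A$.

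Suppose that all rays of the cycle lie in $\{\Re z>K+1\}$ at potentials above $t$. This holds for large $t$. At these potentials $g_{\sigma^js}=L_{s_j}\circ g_{\sigma^{j+1}s}\circ F$. Hence, if $z$ lies on one of the rays at potential at least $t$, one of $E(z),\dots,E^n(z)$ has modulus at least $2\pi A-\pi$. Since $|E(y)|\leq e^{|y|}+K$, for large $A$ this gives
$$\Re z=\log|E(z)-\kappa|>K+2.$$
By continuity in $t$, the rays lie entirely in $\{\Re z>K+1\}$. So they do not land in $\D_K(0)$.
\end{proof}

The next lemma is a version of the usual contraction argument; compare \cite{SZ2}.

\begin{lmm}[Invariant curves land]\label{lmm:curves}
Let $\kappa$ escape and put $X=\C\setminus P$. Let $\Gamma:(-\infty,1]\to X$ be a piecewise smooth curve with $E^Q(\Gamma(t))=\Gamma(t+1)$ for $t\leq0$. Then $\Gamma(t)$ tends to a repelling periodic point as $t\to-\infty$.
\end{lmm}
\begin{proof}
By Lemma~\ref{lmm:bloch}, the pieces $\Gamma([-j,1-j])$ have bounded diameters. Hence $|E^Q(z)-z|$ is bounded on $\Gamma$, and $\Gamma$ is bounded by Lemma~\ref{lmm:size}.

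Inverse branches of $E^Q$ contract the hyperbolic metric of $X$, uniformly as long as their values lie in a given compact subset of $X$. So the hyperbolic lengths of the pieces decrease. If $\Gamma$ accumulates at $z\in X$, these lengths tend to $0$, and $E^Q(z)=z$.

The accumulation set is therefore countable. Being connected, it is a single point $\beta$, and $E^Q(\beta)=\beta$. The points of $P$ escape, so $\beta\in X$, and the contraction shows that $\beta$ is repelling.
\end{proof}

If $\kappa$ escapes, the potentials of the points of $P$ on a cycle of rays are bounded away from $0$. Thus Lemma~\ref{lmm:curves} and Theorem~\ref{thm:known}(1) give the following.

\begin{cor}[Unbroken rays land]\label{cor:unbroken}
If $\kappa$ is not parabolic and lies on no ray of a given periodic cycle of rays, then these rays land at repelling periodic points.
\end{cor}

\begin{lmm}[No access through non-escaping parameters]\label{lmm:access}
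A parameter $\kappa_*$ that escapes in a strip is not the endpoint of a path all of whose other points are non-escaping.
\end{lmm}
\begin{proof}
Choose an integer $a$ with $2\pi a>\sup_j|\Im v_j(\kappa_*)|+2$. For $\kappa$ near $\kappa_*$, let $\Pi_\kappa$ be the part of $\{\Re z>t_*+1\}$ between the rays with addresses $a00\dots$ and $(-a)00\dots$. Take $R$ large, and $J$ such that $\Re v_j(\kappa_*)>R$ for all $j\geq J$.

Suppose that such a path exists. After shortening it, we have $v_J(\kappa)\in\Pi_\kappa$ and $\Re v_J(\kappa)>R$ along the path. Assume that $v_j(\kappa)\in\Pi_\kappa$ and $\Re v_j(\kappa)>R+j-J$ along the path. Then $|v_{j+1}(\kappa)|>e^{R+j-J}-|\kappa|$, so $v_{j+1}(\kappa)$ avoids the left side of $\Pi_\kappa$. It also avoids the two rays, whose points escape. Since $v_{j+1}(\kappa_*)\in\Pi_{\kappa_*}$, the assumption holds for $j+1$. By induction the whole path escapes, a contradiction.
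\end{proof}

\section{Singular orbits on parameter rays}\label{sec:orbit}

In this section $|\kappa|<K$, all addresses have entries of modulus at most $A$, and $\kappa=g_s(t_0)$. Constants $C$ depend only on $K$ and $A$, and may change from line to line.

Put $t_j=F^j(t_0)$, so that $v_j=g_{\sigma^js}(t_j)$. We take $t_*$ large in terms of $K$ and $A$. Then $t_0<t_*$, and $F(t)>t+100$ for $t\geq t_*$. Let $N_*$ be the first index with $t_{N_*}\geq t_*$.

\begin{defn}[Levels]
A \emph{level} is an integer $w>t_*+3$ such that $[w-3,w+3]$ contains no $t_j$. We denote by $I=I(w)$ the first index with $t_I>w$, and by $D(w)$ the least period of $s_0\dots s_{I-1}$. The level is \emph{clear} if $|v_j|\leq e^{w-2}$ for all $j<N_*$.
\end{defn}

Consecutive levels differ by at most $8$, the function $D(w)$ is non-decreasing, and $0\leq I-N_*\leq w$. For a clear level define
\begin{gather*}
H=\{\Re z>w-1\},\qquad S=\{w-1<\Re z<F(w)+1\},\\
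T=\{w-\tfrac12\leq\Re z\leq F(w)+\tfrac12,\ |\Im z|\leq2\pi A+1\}.
\end{gather*}
We have $w+3<t_I<F(w-3)$. So \eqref{eqn:asymp} gives $|v_j|\leq e^{w-2}$ for all $j\leq I$, whereas $|E|\geq e^{w-1}-K>e^{w-2}$ on $\overline H$. The points $v_j$ with $j>I$ lie to the right of $\overline S$. Therefore
\begin{equation}\label{eqn:free}
v_0,\dots,v_{I-1}\notin\overline H,\qquad \overline S\cap P=\{v_I\},\qquad w+2<\Re v_I<F(w)-2 .
\end{equation}

For a word $a_0\dots a_{m-1}$ with $1\leq m\leq I$, the map $L_{a_0}\circ\dots\circ L_{a_{m-1}}$ is defined far to the right. By \eqref{eqn:free} it continues to a branch $\varphi_{a_0\dots a_{m-1}}$ of $E^{-m}$ on $H$. Different words of the same length give different branches, and these have disjoint images. For every address $r$,
\begin{equation}\label{eqn:piece}
g_r(F^{-m}(t))=\varphi_{r_0\dots r_{m-1}}\bigl(g_{\sigma^mr}(t)\bigr),\qquad t\in[w,F(w)].
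\end{equation}
We call the arc \eqref{eqn:piece} the \emph{piece of depth $m$} of $g_r$. It lies in $\varphi_{r_0\dots r_{m-1}}(T)$, and Lemma~\ref{lmm:bloch} gives
\begin{equation}\label{eqn:diam}
\diam\varphi_{r_0\dots r_{m-1}}(T)\leq C\log F(w)\leq Cw .
\end{equation}
As a special case of \eqref{eqn:piece},
\begin{equation}\label{eqn:kappa}
\kappa=\varphi_{s_0\dots s_{I-1}}(v_I).
\end{equation}

The next bound does not depend on the number of steps that the orbit takes before it leaves.

\begin{prp}[Polynomial bound for the singular orbit]\label{prp:orbit}
Let $d$ be the least period of $s_0\dots s_{N_*-1}$. Then $|v_j|\leq Cd^3$ for all $j<N_*$.
\end{prp}
\begin{proof}
Let $M=\max_{j<N_*}|v_j|$, which we may assume to be large. Choose a clear level $w\leq\log M+C$. Fix $j<N_*$ and put $r=\sigma^js$. The point $v_j$ lies on the piece of depth $I-j$ of $g_r$. By \eqref{eqn:diam}, the pieces of depths $1,\dots,\min(d,I-j)$ lie within $Cdw$ of the origin.

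If $I-j>d$, let $\gamma$ be the union of the pieces of depths $d+1,\dots,I-j$. Let $x\in\gamma$ have depth $m$. Then $E^d(x)$ has depth $m-d$ on $g_{\sigma^dr}$. The addresses $r$ and $\sigma^dr$ agree in their first $N_*-j-d$ entries. Put
$$m'=\max\{1,\min\{m-d,\ N_*-j-d\}\}.$$
The pieces of depth $m'$ of the two rays are within $Cw$ of each other. Indeed, for $m'>1$ they lie in the same set \eqref{eqn:diam}, and for $m'=1$ both lie within $Cw$ of the origin. Moreover, $m-m'\leq d+I-N_*\leq d+w$. Following both rays up to depth $m'$, we obtain
$$|E^d(x)-x|\leq C(d+w)w\qquad\text{for all }x\in\gamma .$$
By Lemma~\ref{lmm:size}, $\diam\gamma\leq Cd(d+w)w$. Hence $M\leq Cd^2(\log M)^2$, which implies $M\leq Cd^3$.
\end{proof}

\section{Chains of inverse branches}\label{sec:chains}

In this section we assume the hypotheses of Theorem~\ref{thm:ineq}. By Lemma~\ref{lmm:address}, applied to $\kappa(\tau)$, the entries of $s$ are bounded by $A=A(K,n)$. So Section~\ref{sec:orbit} applies, and constants now depend only on $K$ and $n$. Let $Q$ be the period of $s$. We extend $s_i$ and $\alpha_i=E^i(\alpha)$ periodically to all $i\in\Z$.

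Let $w_0$ be a large constant, to be fixed in Proposition~\ref{prp:area}. Let $w$ be the least level with $w\geq w_0+4\log D(w)$. It exists because $D(w)\leq Q$. Writing $D=D(w)$, we have
\begin{equation}\label{eqn:level}
w_0+4\log D\leq w\leq w_0+8+4\log D.
\end{equation}
Since $I\geq N_*$, Proposition~\ref{prp:orbit} shows that $w$ is clear once $w_0$ is large.

\subsection{Codes}

Let $\Omega^+$ be the strip $S$ slit vertically downward from $v_I$, and let $\Omega^-$ be $S$ slit upward from $v_I$. Both domains are simply connected and disjoint from $P$. Both contain the two ends of the rectangle $T$,
$$T_\ell=T\cap\{\Re z\leq w+\tfrac12\},\qquad T_r=T\cap\{\Re z\geq F(w)-\tfrac12\}.$$
Note that $L_a(T_r)\subset T_\ell$ for $|a|\leq A$. We use the base point $z_*=F(w)\in T_r$.

\begin{defn}[Codes and states]
A \emph{code} is a periodic sequence $(a_i,\epsilon_i)_{i\in\Z}$ of integers $|a_i|\leq A$ and signs $\epsilon_i$. It defines branches $\varphi_i^m$ of $E^{-m}$ on $\Omega_i=\Omega^{\epsilon_i}$ by
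\begin{equation}\label{eqn:rec}
\varphi_i^0=\operatorname{id},\qquad \varphi_{i+1}^{m+1}=\varphi_i^m\circ L_{a_i}\quad\text{on }T_r,
\end{equation}
and analytic continuation. Its \emph{state} at time $i$ is the sequence $\Phi_i=(\varphi_i^m|_{T_r})_{m\geq0}$. The code \emph{lands at $\alpha$} if, for each $i$, we have $\varphi_i^m-\alpha_{i-m}\to0$ locally uniformly as $m\to\infty$.
\end{defn}

By induction on $m$ we have $E\circ\varphi_i^m=\varphi_i^{m-1}$ for $m\geq1$, and $\varphi_i^m=\varphi_{a_{i-m}\dots a_{i-1}}$ for $1\leq m\leq I$.

Put $\delta_i(z)=\dist(z,\partial\Omega_i)$. Let $\gamma_i\subset\Omega_i$ be the path from $z_*$ to $L_{a_i}(z_*)$ that consists of two vertical segments and a horizontal segment at height $\epsilon_i(2\pi A+2)$. Then
\begin{equation}\label{eqn:length}
\int_{\gamma_i}\frac{|dz|}{\delta_i(z)}\leq Cw .
\end{equation}
The \emph{collar} $U_i$ is the union of the disks $\D_{\delta_i(z)/2}(z)$ with $z\in\gamma_i$. By Lemma~\ref{lmm:bloch}, $\diam\varphi_i^m(U_i)\leq Cw$ for $m\geq1$. By \eqref{eqn:rec}, the set $\varphi_i^m(U_i)$ meets $\varphi_{i-1}^{m-1}(U_{i-1})$, and for $m=1$ it meets $T_\ell$. Therefore
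\begin{equation}\label{eqn:linear}
|\varphi_i^m|\leq Cmw\quad\text{on }U_i,\qquad m\geq1.
\end{equation}

The rays in the cycle of $g_s$ are broken, because one of them contains $\kappa$. Hypothesis (2) of Theorem~\ref{thm:ineq} tells us on which side to pass the break.

\begin{lmm}[The broken ray lands]\label{lmm:broken}
There is a code of the form $(s_i,\epsilon_i)$ that lands at $\alpha$.
\end{lmm}
\begin{proof}
For a parameter $\kappa(\tau)$ close to $\kappa$, consider the $Q$ arcs $g_{\sigma^is}([w,F(w)])$. By \eqref{eqn:asymp} they are graphs over intervals of the real axis.

None of them contains $v_I(\kappa(\tau))$. For $i\not\equiv I\pmod Q$ this holds at $\kappa$, hence nearby. For $i\equiv I$, note that \eqref{eqn:piece} and \eqref{eqn:kappa} persist near $\kappa$. If $v_I(\kappa(\tau))$ were on the arc, they would put $\kappa(\tau)$ on the landing ray $g_s$, which is impossible.

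Choose $\tau_l\to1$ along which each arc passes $v_I$ on a constant side. Let $\epsilon_i=+$ if the arc with index $i$ passes above $v_I$, and $\epsilon_i=-$ otherwise. This defines a code of period $Q$. Put
$$y_m(\tau)=g_s^{\kappa(\tau)}(F^{1-m}(w)).$$
For fixed $m$ and large $l$, the branches \eqref{eqn:rec} of depth at most $m$ are also defined for $\kappa(\tau_l)$, on the strips slit from $v_I(\kappa(\tau_l))$. These slit strips contain the corresponding arcs. So the branches pull the arcs back to the rays, and $y_m(\tau_l)\to\varphi_m^m(z_*)$ as $l\to\infty$.

The paths $\varphi_m^m(\gamma_m)$, $m\geq0$, join up to a curve as in Lemma~\ref{lmm:curves}. Let $\beta$ be its repelling landing point. Choose a small disk $B$ around $\beta$ such that, for parameters near $\kappa$, a branch $\chi$ of $E^{-Q}$ contracts $B$ into itself and fixes the continuation of $\beta$. Choose $m_0$ so that for $m\geq m_0$ the point $\varphi_m^m(z_*)$ lies in $B$ and is mapped by $\chi$ to $\varphi_{m+Q}^{m+Q}(z_*)$. Then choose $\tau_0$ close to $1$ with $y_{m_0}(\tau)\in B$ for $\tau>\tau_0$.

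For each $j$, both $y_{m_0+jQ}(\tau)$ and $\chi^j(y_{m_0}(\tau))$ are continuous solutions $y$ of $E_{\kappa(\tau)}^{jQ}(y)=y_{m_0}(\tau)$ on $(\tau_0,1)$. They agree at $\tau_l$ for large $l$. Since there are no critical points, they agree on the whole interval. So $g_s$ lands at the continuation of $\beta$ for $\tau>\tau_0$, and $\beta=\alpha$.

Thus $\varphi_m^m(\gamma_m)\to\alpha$. Koebe's distortion theorem gives $\varphi_m^m\to\alpha$ locally uniformly. Applying $E,\dots,E^{Q-1}$, we see that the code lands at $\alpha$.
\end{proof}

\begin{lmm}[Many different states]\label{lmm:states}
There is a code that lands at $\alpha$ and in which any $D$ consecutive states are different.
\end{lmm}
\begin{proof}
For the code of Lemma~\ref{lmm:broken}, choose $i_0$ and $p\geq1$ with $\Phi_{i_0}=\Phi_{i_0+p}$ and with $p$ minimal. Comparing the limits of the two states shows that $n$ divides $p$. Repeat the entries with indices $i_0,\dots,i_0+p-1$ periodically. By \eqref{eqn:rec} and induction on $m$, the states of the new code are $\Phi_{i_0},\dots,\Phi_{i_0+p-1}$, repeated periodically. So the new code lands at $\alpha$, and any $p$ consecutive states are different. It remains to show that $p\geq D$.

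Suppose that $p<D$. From now on $a_i$ and $\varphi_i^m$ refer to the new code. No word $a_{i-I}\dots a_{i-1}$ equals $s_0\dots s_{I-1}$, since the latter has least period $D$. By \eqref{eqn:kappa}, the simply connected domain $\varphi_{a_{i-I}\dots a_{i-1}}(S)$ omits $\kappa$. By \eqref{eqn:free} it omits the other points of $P$ as well. Hence every $\varphi_i^m$ extends univalently to the whole strip $S$.

Put $a=a_0a_1\dots$. Induction on $m$ now shows that the rays in the cycle of $g_a$ extend to $(0,\infty)$, with
$$g_{\sigma^{i-m}a}(F^{-m}(t))=\varphi_i^m(g_{\sigma^ia}(t)),\qquad t\in[w,F(w)].$$
So $g_a$ lands at $\alpha$. By Theorem~\ref{thm:known}(3), the rays $g_a$ and $g_s$ land together for $\kappa(\tau)$ close to $\kappa$. By Theorem~\ref{thm:known}(4), $Q\leq p$. This contradicts $p<D\leq Q$.
\end{proof}

\subsection{Length and area}

\begin{prp}[Main estimate]\label{prp:area}
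If $w_0$ is large enough, then $\log|\lambda|\leq Cw^2/D$.
\end{prp}
\begin{proof}
We may assume that $\log|\lambda|\geq1/D$. The constants below do not depend on $w_0$.

Take the code from Lemma~\ref{lmm:states}. Its period $p$ is a multiple of $n$. Let $k$ be a linearizing coordinate at $\alpha$, so that $k\circ E^n=\lambda k$. Define $\psi_i:\Omega_i\to\C/2\pi i\Z$ by
$$\psi_i=\log(k\circ\varphi_i^m)+\frac{m-i}{n}\Log\lambda,\qquad m\equiv i\pmod n .$$
On each compact subset of $\Omega_i$ this is defined for large $m$ and does not depend on $m$. Here $k\circ\varphi_i^m\neq0$, because $S$ misses the cycle of $\alpha$. Each $\psi_i$ is injective, and
\begin{equation}\label{eqn:psi}
\psi_{i+1}(z_*)=\psi_i(L_{a_i}(z_*)),\qquad \psi_{i+p}=\psi_i-\frac pn\Log\lambda .
\end{equation}

\emph{Length.} Let $\ell_i$ be the length of $\psi_i(\gamma_i)$. By \eqref{eqn:psi}, the average of $\ell_i$ over a period is at least $\frac1n\log|\lambda|$. So there is a set $J$ of $D$ consecutive indices with
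\begin{equation}\label{eqn:sum}
\sum_{i\in J}\ell_i\geq\frac Dn\log|\lambda| .
\end{equation}
By \eqref{eqn:length} there is $z_i\in\gamma_i$ with $|\psi_i'(z_i)|\,\delta_i(z_i)\geq\ell_i/(Cw)$. Since $|\psi_i'|^2$ is subharmonic,
\begin{equation}\label{eqn:energy}
\iint_{U_i}|\psi_i'|^2\,dx\,dy\geq\frac{\ell_i^2}{Cw^2}.
\end{equation}

\emph{Overlaps.} Consider the torus $\mathbb T=\C/(2\pi i\Z+\Z\Log\lambda)$. We claim that each point of $\mathbb T$ equals $\psi_i(z)$ for at most four pairs $(i,z)$ with $i\in J$ and $z\in U_i$.

Let $(i,z)$ and $(i',z')$ give the same point. By the definition of $\psi_i$, there is an integer $h$ such that
\begin{equation}\label{eqn:offset}
\varphi_i^m(z)=\varphi_{i'}^{m+h}(z')
\end{equation}
for all large $m\equiv i\pmod n$. Applying $E$, we get \eqref{eqn:offset} whenever both sides are defined. The offset $h$ is determined by
$$\Re\psi_{i'}(z')-\Re\psi_i(z)=\frac{h+i-i'}{n}\log|\lambda| ,$$
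so offsets add when we compare three pairs. By Lemma~\ref{lmm:bloch}, \eqref{eqn:length} and \eqref{eqn:psi}, the left side has modulus at most $CDw$. Hence $|h|\leq CD^2w$.

Suppose that $h\geq2$. Taking $m=0$ in \eqref{eqn:offset} gives $E(z)=\varphi_{i'}^{h-1}(z')$. Since $z\in S$, the estimates \eqref{eqn:linear} and \eqref{eqn:level} yield
$$e^{w-1}-K\leq|E(z)|\leq CD^2w^2\leq Ce^{w/2}w^2 .$$
We fix $w_0$ so large that this is false for all $w\geq w_0$. By symmetry, all offsets satisfy $|h|\leq1$.

The pairs over a given point therefore fall into at most two classes, with offset $0$ inside each class. If $h=0$, then $z=z'$ and $\varphi_i^m(z)=\varphi_{i'}^m(z)$ for all $m$. If also $\epsilon_i=\epsilon_{i'}$, then these branches agree on all of $\Omega_i$. In that case $\Phi_i=\Phi_{i'}$, and so $i=i'$. Each class thus has at most two elements, which proves the claim.

\emph{Area.} The torus has area $2\pi\log|\lambda|$. The claim and \eqref{eqn:energy} give
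$$\sum_{i\in J}\ell_i^2\leq Cw^2\log|\lambda| .$$
By \eqref{eqn:sum} and the Cauchy--Schwarz inequality, the left side is at least $D(\log|\lambda|)^2/n^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Proposition~\ref{prp:area} and \eqref{eqn:level} give $\log|\lambda|\leq C(1+\log D)^2/D$. Since $N\leq I$, we have $d\leq D$. The function $(1+\log x)^2/x$ decreases for $x\geq e$, so the theorem follows after enlarging $C$.
\end{proof}

\section{Landing at repelling points}\label{sec:landing}

\subsection{Limits of landing points}

We call a pair $(\kappa,\alpha)$ \emph{good} if $\alpha$ is a repelling periodic point of $E_\kappa$ at which a periodic ray lands. By Theorem~\ref{thm:known}(3) this is an open condition. We now show that it is also closed, except at parameters that escape in a strip.

\begin{prp}[Limits of good pairs]\label{prp:closed}
Suppose that $\kappa_0$ does not escape in a strip. Let $\alpha(\kappa)$ be the local continuation of a repelling periodic point of $E_{\kappa_0}$. If $(\kappa_l,\alpha(\kappa_l))$ is good for a sequence $\kappa_l\to\kappa_0$, then $(\kappa_0,\alpha(\kappa_0))$ is good.
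\end{prp}
\begin{proof}
Suppose that it is not good. Then $\kappa_0$ is not parabolic, by Theorem~\ref{thm:known}(2). After a small perturbation, the $\kappa_l$ are not parabolic either. Let $s^l$ be the address of a periodic ray landing at $\alpha(\kappa_l)$. Join $\kappa_l$ to $\kappa_0$ by a path that avoids the countable set of parabolic parameters, in such a way that the diameters of these paths tend to $0$.

Let $\kappa_l'$ be the first point of the path at which $g_{s^l}$ does not land at $\alpha$. Then $\kappa_l'$ lies on a ray of the cycle of $g_{s^l}$. Otherwise $g_{s^l}$ would land at a repelling point by Corollary~\ref{cor:unbroken}, and this point would be $\alpha(\kappa_l')$ by Theorem~\ref{thm:known}(3). We shift $s^l$, and replace $\alpha$ by the corresponding point of its cycle, so that $\kappa_l'\in g_{s^l}$.

The hypotheses of Theorem~\ref{thm:ineq} now hold at $\kappa_l'$, with $K$ and $n$ independent of $l$. Let $w_l,I_l,D_l$ be the numbers from Section~\ref{sec:chains}. The multipliers converge to that of $\alpha(\kappa_0)$, whose modulus exceeds $1$. So Proposition~\ref{prp:area} and \eqref{eqn:level} show that $D_l$ and $w_l$ are bounded.

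If $I_l=I$ along a subsequence, then \eqref{eqn:asymp} gives in the limit
$$\Re v_j(\kappa_0)\geq F^{j-I}(t_*)-1,\qquad |\Im v_j(\kappa_0)|\leq2\pi A+1\qquad(j\geq I).$$
Then $\kappa_0$ escapes in a strip, contrary to the hypothesis. Hence $I_l\to\infty$.

There are only finitely many addresses with bounded entries and bounded period. Along a subsequence, therefore, $w_l=w$ is constant and one periodic address $r$ agrees with $s^l$ in the first $I_l$ entries. The point $\kappa_0$ lies on no ray of the cycle of $g_r$, because it does not escape in a strip. By Corollary~\ref{cor:unbroken}, the ray $g_r$ of $E_{\kappa_0}$ lands at a repelling periodic point $\beta$.

Let $\varphi_l$ be the branch $\varphi_{r_0\dots r_{I_l-1}}$ on $H$ for the parameter $\kappa_l'$. By \eqref{eqn:piece}, it maps an arc in $T$ joining $T_\ell$ to $T_r$ onto the piece of depth $I_l$ of $g_r$. These pieces tend to $\beta$, by the uniformity in Theorem~\ref{thm:known}(3). Koebe's distortion theorem gives $\varphi_l\to\beta$ uniformly on $T$. By \eqref{eqn:kappa}, $\kappa_l'\in\varphi_l(T)$. So $\kappa_0=\beta$ is periodic, which is impossible for the omitted value of $E_{\kappa_0}$.
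\end{proof}

\subsection{Proof of Landing Theorem}

\begin{proof}[Proof of Landing Theorem~\ref{thm:main}]
Suppose that $\kappa_0$ does not escape in a strip, and let $\alpha$ be a repelling point of $E_{\kappa_0}$ of period $n$. If $\kappa_0\in\overline{\mathcal H}$, then $(\kappa_0,\alpha)$ is good by Theorem~\ref{thm:known}(2) and Proposition~\ref{prp:closed}.

It remains to consider the possibility that $\kappa_0$ lies in a component $V$ of $\C\setminus\overline{\mathcal H}$. Assume that $(\kappa_0,\alpha)$ is not good. By Theorem~\ref{thm:param}, no parameter in $V$ escapes, and $\alpha$ continues along every path in $V$ as a repelling point. Along such a path goodness is both open and closed. So none of these continuations is good.

Let $\kappa_*\in\partial V$ be accessible from $V$. Continue $\alpha$ along a path in $V$ ending at $\kappa_*$, and let $\alpha_*$ be the limit. Suppose that $\alpha_*$ is repelling. By openness, $(\kappa_*,\alpha_*)$ is not good. Since $\kappa_*\in\overline{\mathcal H}$, the first paragraph shows that $\kappa_*$ escapes in a strip. This contradicts Lemma~\ref{lmm:access}. Hence $\kappa_*$ belongs to the set $\mathcal J$ of parameters with an indifferent cycle of period dividing $n$.

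For bounded $\kappa$, such cycles are uniformly bounded. Indeed, the image of a point with very negative real part follows the singular orbit closely for $n$ steps, so this point cannot have period dividing $n$. Also, the real parts along an indifferent cycle add up to $0$. So all real parts are bounded, and hence so is the cycle. By Theorem~\ref{thm:param}(2), $\mathcal J$ is therefore a closed, locally finite union of analytic arcs. Accessible points are dense in $\partial V$, so $\partial V\subset\mathcal J$.

The set $\partial V$ is uncountable. So it contains a point near which $\mathcal J$ is a single smooth arc and the multiplier of the indifferent cycle is a local coordinate. On one side of this arc the cycle is attracting. The other side must then lie in $V$.

Choose a point of the arc where the multiplier is a root of unity of order $q>n$. At this point a cycle of period at least $q$ bifurcates, and it is attracting for some nearby parameters. These parameters are not in $V$. So they also have a non-repelling cycle of period dividing $n$, which contradicts Theorem~\ref{thm:param}(1).
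\end{proof}

\section{Appendix A}

Both estimates below hold for every $\kappa$, with absolute constants.

\begin{lmm}[Periodicity bounds inverse branches]\label{lmm:bloch}
Let $\psi$ be holomorphic on a domain $U$, with $\exp\circ\,\psi$ injective. Then
$$|\psi'(z)|\leq\frac{4\pi}{\dist(z,\partial U)}.$$
This applies to every branch of $E^{-m}$ with $m\geq1$.
\end{lmm}
\begin{proof}
The map $\psi$ is univalent, and its image contains no disk of radius greater than $\pi$. Apply Koebe's $1/4$ theorem.
\end{proof}

\begin{lmm}[Curves that move little are small]\label{lmm:size}
Let $d\geq1$, and let $\gamma$ be a curve on which $|E^d(z)-z|\leq B$. Then $\diam\gamma\leq20d(B+2\pi)$.
\end{lmm}
\begin{proof}
We may assume that $\gamma$ is compact. Write $\diam E^d(\gamma)=4d\rho$, and assume that $\rho>0$. A connected set covered by $d$ disks of radius $\rho$ has diameter at most $2d\rho$. So there is $x\in\gamma$ such that the disk of radius $\rho$ around $y=E^d(x)$ contains none of the $d$ singular values of $E^d$. Let $\psi$ be the branch of $E^{-d}$ on this disk with $\psi(y)=x$.

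Follow $\gamma$ from $x$, in a suitable direction, up to the first point $x'$ with $|E^d(x')-y|=\rho/2$. Then $x'=\psi(E^d(x'))$, and Lemma~\ref{lmm:bloch} gives $|x'-x|\leq4\pi$. Hence $\rho/2\leq4\pi+2B$, and
$$\diam\gamma\leq4d\rho+2B\leq20d(B+2\pi).\qedhere$$
\end{proof}

\end{document}
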